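\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\kk}{\mathfrak k}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Concentration on geodesic nets]{Positive solutions concentrating on
geodesic nets in closed Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed Riemannian manifold $(M,g)$ of dimension $N\ge2$ we study the equation
$$-\eps^2\Delta_gu+u=u^p$$
with $p$ subcritical. Consider an embedded stationary geodesic net with positive
weights, whose angles exceed $\pi/3$ and whose length preserving Jacobi fields all
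come from isometries. We prove that it is the concentration set of a family of
positive solutions defined for all small $\eps$. If $N\ge3$, such nets exist for
every metric, and there are concentration sets of every Hausdorff dimension
between $1$ and $N$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $N\ge2$.
For $\eps>0$ and $p>1$, with $p<\frac{N+2}{N-2}$ if $N\ge3$, we consider the problem
\begin{equation}\label{P}
-\eps^2\Delta_gu+u=u^p,\qquad u>0\quad\text{in }M.
\end{equation}
We call a compact set $K\subset M$ a \emph{concentration set} if \eqref{P} has
solutions $u_\eps$, for all small $\eps$, such that $u_\eps\to0$ locally uniformly
in $M\setminus K$ and $\liminf_{\eps\to0}\sup_Bu_\eps\ge1$ for every open set $B$
which meets $K$.

Concentration at points is governed by the scalar curvature. This was shown by
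Byeon--Park \cite{BP} for least energy solutions, by Micheletti--Pistoia \cite{MP}
for solutions with one peak, and by Dancer--Micheletti--Pistoia \cite{DMP} for
clusters of peaks.

\medskip
For the corresponding Neumann problem, Ni \cite{Ni} conjectured that concentration
sets of every dimension $1,\dots,N-1$ occur. Solutions concentrating on the
boundary, or on nondegenerate minimal submanifolds of it, were found by
Malchiodi--Montenegro \cite{MM} and Mahmoudi--Malchiodi \cite{MaM}. See also del
Pino--Kowalczyk--Wei \cite{DKW} for the Schr\"odinger equation. In these works the
limit set is smooth and $\eps$ has to avoid resonant values. On manifolds with a
special structure, Clapp--Ghimenti--Micheletti \cite{CGM} obtained concentration
on submanifolds by reducing the dimension.

\medskip
Much less is known about singular limit sets. Malchiodi \cite{M} constructed
positive solutions in $\R^N$ made of three chains of peaks along half lines with a
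common origin. Ao--Musso--Wei \cite{AMW} then found solutions of the Neumann
problem in a planar domain which concentrate on three segments with a common
endpoint. This is the closest predecessor of the present work.
Ao--Musso--Pacard--Wei \cite{AMPW} used balanced planar networks to build sign
changing entire solutions, and Ao--Chan--Wei \cite{ACW} placed chains of peaks on
boundary arcs. These constructions parallel those of Kapouleas \cite{Ka} and
Butscher--Mazzeo \cite{BM} for constant mean curvature hypersurfaces.

They lead to the question whether general stationary geodesic nets, with any
number of junctions and in a curved space of any dimension, are concentration
sets. To our knowledge this has remained open. We answer it as follows. Here $U$
is the positive radial solution in $H^1(\R^N)$ of $-\Delta U+U=U^p$.

\begin{thm}\label{main}
Every wide regular net $\Gamma$ is a concentration set. More precisely, there are
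$\sigma,L_0>0$ with the following property. If $L_0\le L\le\frac12\log\frac1\eps$,
there are a solution $u$ of \eqref{P} and a finite set $Q\subset M$, at Hausdorff
distance at most $e^{-\sigma L}$ from $\Gamma$, such that
$$\Big\|u-\sum_{q\in Q}U\big(d_g(\cdot,q)/\eps\big)\Big\|_{L^\infty(M)}\le e^{-L/2}.$$
The set $Q$ is a union of chains, one for each edge $e$ of $\Gamma$, in which
consecutive points are at distance $\eps\,(L-\log w_e+O(1/L))$.
\end{thm}

The terms in the statement have the following meaning. Let $r_0$ be the
injectivity radius of $M$.

\begin{defn}\label{net}
A \emph{net} is a finite connected simple graph with at least one edge, together
with a point $x_v\in M$ for each vertex $v$ and a weight $w_e>0$ for each edge
$e$. Each edge is realized as a geodesic of length in $(0,r_0)$, and
$$\sum_{e\ni v}w_e\tau_{v,e}=0\quad\text{for every }v,$$
where $\tau_{v,e}$ is the unit tangent of $e$ pointing away from $x_v$.

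The net is \emph{wide} if it is embedded and any two edges with a common vertex
form an angle larger than $\pi/3$.

A \emph{flex} is a continuous vector field $J$ along the net which on each edge is
a Jacobi field with constant tangential component, and which satisfies
$\sum_{e\ni v}w_e\nabla_{\tau_{v,e}}J=0$ for every $v$. The net is \emph{regular}
if every flex is the restriction of a Killing field of $M$.
\end{defn}

Long edges and loops are included by subdividing them. Regularity is weaker than
nondegeneracy of the weighted length, since Killing fields are allowed and since
Jacobi fields which change the length of some edge play no role. Nondegeneracy
itself is generic, by a result of Staffa \cite{S}.

\begin{thm}[Staffa]
For a Baire generic smooth metric on $M$, every embedded net with integer weights
is nondegenerate: each Jacobi field of the weighted length is tangent to the edges.
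\end{thm}

A flex of an embedded net which is tangent to the edges vanishes at each vertex of
degree at least three. If there is such a vertex, it then vanishes everywhere.
Hence we obtain the following.

\begin{cor}
For a generic metric, every connected embedded geodesic graph whose edges meet in
threes at angles $2\pi/3$ is a concentration set.
\end{cor}

Nets with integer weights are dense for generic metrics, by Liokumovich--Staffa
\cite{LS}, but that result gives no control on the angles. With real weights we
can meet the hypotheses of Theorem \ref{main} for every metric.

\begin{thm}\label{exist}
Let $N\ge3$. For every metric $g$ and every $\eta>0$ there is an $\eta$-dense wide
regular net in $M$ whose vertices all have degree three.
\end{thm}

\begin{thm}\label{dim}
Let $N\ge3$. For every metric $g$ and every real $s\in[1,N]$ there is a connected
concentration set of Hausdorff dimension $s$. The manifold $M$ itself is a
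concentration set.
\end{thm}

All our solutions are sums of peaks, unlike the layers of \cite{MM,MaM,DKW}. This
is why no resonance appears and why $p$ is subcritical. We do not claim that the
hypotheses of Theorem \ref{main} are necessary.

\medskip
Theorem \ref{main} is proved by a Lyapunov--Schmidt reduction. There are about
$1/(\eps L)$ peaks, so the errors in the usual expansion of the reduced equations
cannot be summed along a chain. We use instead the conservation of the stress
tensor, in the spirit of the balancing formula of \cite{KKS}, which makes these
errors cancel in pairs. Section \ref{prel} fixes the notation and derives Theorem
\ref{main} from three propositions, which are proved in Sections \ref{redux} and
\ref{reduced}. Theorems \ref{exist} and \ref{dim} are proved in Section
\ref{nets}. Two technical lemmas are postponed to Appendix \ref{app}.

\section{Preliminaries and outline of the proof of Theorem \ref{main}}\label{prel}

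\subsection{The length functions}
Fix a graph and let $x=(x_v)$ be the positions of its vertices. The length
$\ell_e(x)$ of an edge is smooth, and its gradient with respect to an endpoint
$x_v$ is $-\tau_{v,e}$. So the balance condition in Definition \ref{net} reads
$$\mathcal B(x,w):=\sum_ew_e\nabla\ell_e(x)=0\quad\text{in }\bigoplus_vT_{x_v}M.$$
Let $\kk(x)$ be the space of vectors $(X(x_v))_v$ with $X$ a Killing field. For
all $x$ and $w$ we have
\begin{equation}\label{perp}
\mathcal B(x,w)\perp\kk(x).
\end{equation}
We set $Rz=(\la\nabla\ell_e,z\ra)_e$ and, for a net, $H=\sum_ew_e\nabla^2\ell_e$.

Let $J$ be the field which is a Jacobi field on each edge and takes the values
$z_v$ at the vertices. Then $Rz=0$ means that the tangential component of $J$ is
constant on each edge, and in that case
$(Hz)_v=-\sum_{e\ni v}w_e\nabla_{\tau_{v,e}}J$. Killing fields give flexes, so the
net is regular if and only if
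\begin{equation}\label{reg}
\ker H\cap\ker R=\kk(x).
\end{equation}
Equivalently, the differential $(z,\dot w)\mapsto Hz+R^*\dot w$ of $\mathcal B$ has
range $\kk(x)^\perp$.

\subsection{The rescaled problem}
In the rest of this section, in Sections \ref{redux} and \ref{tens}, and in Lemma
\ref{two}, we use the metric $\hat g=\eps^{-2}g$ and write $|x-y|$ for its
distance. The equation becomes $-\Delta u+u=u^p$. We always assume that $L$ is
large and that $\eps\le e^{-2L}$. The symbol $o(1)$ refers to $L\to\infty$.

Let $\Pi_x^y:T_yM\to T_xM$ be the parallel transport along the minimizing
geodesic, multiplied by a smooth cut-off function of $d_g(x,y)$ which equals one
near zero and is supported in $[0,r_0)$. We drop the indices when they are clear.
Rescaling the corresponding estimates for $g$ gives
\begin{equation}\label{transp}
|\nabla_x\Pi_x^y|\le C\eps^2|x-y|,\qquad
|\Pi_x^y\Pi_y^z-\Pi_x^z|\le C\eps^2(|x-y|+|y-z|)^2.
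\end{equation}

The function $U$ is unique and satisfies $U(0)>1$ and $U(r)\le Ce^{-r}$. The
bounded solutions of $-\Delta\phi+\phi=pU^{p-1}\phi$ in $\R^N$ are the linear
combinations of $\partial_1U,\dots,\partial_NU$ (see \cite{GNN,K,NT}). Let $G$ be
the decaying fundamental solution of $-\Delta+1$ in $\R^N$, and put
$\alpha=\frac12\min\{p-1,1\}$. Variation of constants in the radial equation gives
a constant $\beta>0$ such that
\begin{equation}\label{UG}
|U-\beta G|+|U'-\beta G'|\le Ce^{-(1+\alpha)r}\quad\text{for }r\ge1.
\end{equation}
The attraction between two peaks will be $\Psi=-\beta^2G'$. By the asymptotics of
Bessel functions, as $r\to\infty$,
\begin{equation}\label{Psi}
\Psi(r)\sim c\,r^{\frac{1-N}2}e^{-r},\qquad(\log\Psi)'=-1+O(1/r),\qquad
(\log\Psi)''=O(1).
\end{equation}

\subsection{The approximate solution}
Take any subdivision of the graph of $\Gamma$ and call its vertices \emph{nodes}.
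We write $n_{ij}$ for the graph distance between two nodes, and $i\sim j$ if
$n_{ij}=1$. Fix $\kappa\in(0,1)$. A configuration $q=(q_i)$ of points of $M$,
indexed by the nodes, is \emph{admissible} if $r_{ij}=|q_i-q_j|$ satisfies
\begin{equation}\label{adm}
|r_{ij}-L|\le1/\kappa\quad\text{if }i\sim j,\qquad
r_{ij}\ge L\max\{1+\kappa,\kappa n_{ij}\}\quad\text{if }n_{ij}\ge2.
\end{equation}
Constants may depend on $M,g,p,\Gamma,\kappa$, but not on $\eps$, $L$, the
subdivision or $q$. We also fix $\theta>0$ such that
\begin{equation}\label{theta}
(1-2\theta)\min\{1+\kappa,\,1.02\}>1.
\end{equation}

Put $\rho_i(x)=|x-q_i|$ and $\rho=\min_i\rho_i$. The number of nodes at a given
graph distance from a given node is bounded. Hence at each point at most
$C(1+t/L)$ indices satisfy $\rho_j\le t$, and
\begin{equation}\label{sum}
\sum_{j:\ \rho_j\ge t}e^{-\rho_j}\le C(1+t/L)e^{-t}\quad\text{for }t\ge0.
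\end{equation}

As in \cite{MP}, we transplant $U$ by normal coordinates. Let $\chi$ be a cut-off
function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
$$U_i=\chi(\rho_i/L)\,U(\rho_i),\qquad W=\sum_iU_i.$$
Let $Z(y)=-\zeta(|y|)y$, where $0\le\zeta\in C_c^\infty(0,1)$ is normalized by
$\int_{\R^N}Z^k\partial_lU=\delta_{kl}$. We put
$Z_i(x)=Z(\exp_{q_i}^{-1}x)\in T_{q_i}M$, extended by zero outside $B(q_i,1)$.

\subsection{Outline of the proof of Theorem \ref{main}}
We first solve the equation up to one vector for each peak.

\begin{prop}\label{red}
For every admissible $q$ there are $u=W+\phi\in C^2(M)$ and $c_i\in T_{q_i}M$ such that
\begin{equation}\label{proj}
-\Delta u+u-u_+^p=\sum_i\la c_i,Z_i\ra
\end{equation}
and
\begin{equation}\label{bounds}
\|\phi\|_{C^1}\le Ce^{-(\frac12+\alpha)L},\qquad
|u|+|\nabla u|\le Ce^{-(1-\theta)\rho}.
\end{equation}
Moreover $u\in C^1(M)$ and the $c_i$ depend continuously on $q$.
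\end{prop}

We define the \emph{force} $F_i\in T_{q_i}M$ on the $i$-th peak by
$$\la F_i,\nu\ra=\int_M\la c_i,Z_i\ra\,\la\nabla u,\Pi_x^{q_i}\nu\ra,
\qquad\nu\in T_{q_i}M.$$
By \eqref{bounds} and the normalization of $Z$,
\begin{equation}\label{Fc}
|F_i-c_i|\le o(1)|c_i|.
\end{equation}

Next we write the forces as sums of tensions carried by the pairs $i\sim j$. Let
$e_{ij}\in T_{q_i}M$ be the unit vector pointing to $q_j$.

\begin{prop}\label{force}
There is $\sigma_0\in(0,1)$ such that for every admissible $q$ there are vectors
$P_{ij}\in T_{q_i}M$, for $i\sim j$, satisfying
\begin{gather}
F_i=\sum_{j\sim i}P_{ij}+O(\eps^2),\qquad P_{ij}+\Pi P_{ji}=O(\eps^2),\label{cons}\\
P_{ij}=\Psi(r_{ij})e_{ij}+O\big(e^{-(1+\sigma_0)L}\big).\label{law}
\end{gather}
\end{prop}

Only the errors in \eqref{cons} will be added up along a chain. This lets us find
an equilibrium.

\begin{prop}\label{equil}
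Let $\Gamma$ be wide and regular. For suitable $\kappa,\sigma>0$ there are a
subdivision and an admissible $q$ with $F_i=0$ for all $i$, such that $Q=\{q_i\}$
has the position and the spacing described in Theorem \ref{main}.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Take $q$ from Proposition \ref{equil}. By \eqref{Fc} all the $c_i$ vanish. So
$-\Delta u+u=u_+^p$, and $u>0$ by the maximum principle. The estimate for $u$
follows from \eqref{sum} and \eqref{bounds}. The choice $L=\frac12\log\frac1\eps$
shows that $\Gamma$ is a concentration set.
\end{proof}

\section{The reduction to finite dimension}\label{redux}

In this section we prove Proposition \ref{red}. Estimates which are uniform in the
number of peaks go back to Lin--Ni--Wei \cite{LNW} and Ao--Wei--Zeng \cite{AWZ}.
Here the sup norm is enough.

\begin{lem}\label{lin}
For every $h\in C(M)$ the problem
$$-\Delta\phi+\phi-pW^{p-1}\phi=h+\sum_i\la c_i,Z_i\ra,\qquad
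\int_M\phi Z_i=0\ \text{ for all }i$$
has a unique solution, and $\|\phi\|_{C^1}+\max_i|c_i|\le C\|h\|_\infty$.
\end{lem}

\begin{proof}
The problem is Fredholm of index zero, and local elliptic estimates hold
uniformly. So it suffices to bound $\|\phi\|_\infty+\max|c_i|$. Suppose that along
a sequence with $L\to\infty$ this quantity equals $1$ while $\|h\|_\infty\to0$.

Choose any sequence of nodes $i$ and use normal coordinates at $q_i$. A subsequence
of $(\phi,c_i)$ converges locally to a pair $(\phi_\infty,c)$, with $\phi_\infty$
bounded, such that
$$-\Delta\phi_\infty+\phi_\infty-pU^{p-1}\phi_\infty=\la c,Z\ra\ \text{ in }\R^N,
\qquad\int_{\R^N}\phi_\infty Z=0.$$
Testing with $\partial_kU$ gives $c=0$. Then $\phi_\infty$ is a combination of the
$\partial_kU$, and the constraint gives $\phi_\infty=0$.

Since the nodes were arbitrary, $\max|c_i|\to0$ and $\phi\to0$ uniformly on
$\{\rho\le t\}$ for every $t$. By \eqref{sum}, $W\le C(1+\rho)e^{-\rho}$, so
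$\|W^{p-1}\phi\|_\infty\to0$. The maximum principle for $-\Delta+1$ now gives
$\|\phi\|_\infty\to0$, a contradiction.
\end{proof}

\begin{lem}\label{err}
The error $\mathcal E=\Delta W-W+W^p$ satisfies
$\|\mathcal E\|_\infty\le Ce^{-(\frac12+\alpha)L}$.
\end{lem}

\begin{proof}
We have $\Delta\rho_i=(N-1)/\rho_i+O(\eps^2\rho_i)$ on the support of $U_i$. Hence
$\Delta U_i-U_i+U_i^p=O(e^{-L})$, and the supports have bounded overlap. At a
point where $\rho=\rho_i$, \eqref{adm} and \eqref{sum} give
$\Sigma:=\sum_{j\ne i}U_j\le Ce^{-\max\{L/2,\,L-\rho\}}$. Since
$2\alpha\le\min\{p-1,1\}$,
$$\Big|W^p-\sum_jU_j^p\Big|\le C\big(e^{-2\alpha\rho}\Sigma+\Sigma^p\big)
\le Ce^{-(\frac12+\alpha)L}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{red}]
We apply Lemma \ref{lin} with
$$h=\mathcal E+\mathcal N(\phi),\qquad
\mathcal N(\phi)=(W+\phi)_+^p-W^p-pW^{p-1}\phi.$$
On a ball of radius $Ce^{-(\frac12+\alpha)L}$ about $0$ in $C(M)$, the map
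$\mathcal N$ has Lipschitz constant $o(1)$. For a suitable $C$, the contraction
principle gives a unique $\phi$ in this ball which satisfies \eqref{proj} and the
constraints. The first bound in \eqref{bounds} follows from Lemma \ref{lin}.
Continuity in $q$ follows from uniqueness and elliptic compactness.

It remains to prove the decay. Fix $t_1\ge1$ such that $u_+^{p-1}\le\theta$ on
$\{\rho\ge t_1\}$. On this set $\Delta u=b(x)u$ with $b\ge1-\theta$. Choose $\mu$
with $1-\theta<\mu<\sqrt{1-\theta}$, and let $\varphi(y)$ be the mean of
$e^{\mu y\cdot\omega}$ over $\omega\in S^{N-1}$. Fix $t_2$ such that
$\varphi\ge e^{(1-\theta)t_2}$ on $|y|=t_2$. In normal coordinates on any ball of
radius $t_2$ we have $\Delta\varphi\le(1-\theta)\varphi$, because $\eps$ is small.
By comparison,
$$|u(x)|\le e^{-(1-\theta)t_2}\sup_{B(x,t_2)}|u|\quad\text{if }\rho(x)\ge t_1+t_2.$$
Iterating this inequality bounds $u$, and interior estimates then bound $\nabla u$.
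\end{proof}

\section{The reduced problem}\label{reduced}

\subsection{The tensions}\label{tens}
Let $u$ be given by Proposition \ref{red}. Its stress tensor
$$S=\Big(\frac12|\nabla u|^2+\frac12u^2-\frac{u_+^{p+1}}{p+1}\Big)\hat g-du\otimes du$$
satisfies
\begin{equation}\label{divS}
\dv S=\sum_i\la c_i,Z_i\ra\,du,\qquad|S|\le Ce^{-2(1-\theta)\rho}.
\end{equation}
We localize \eqref{divS} with a Lipschitz partition of unity. Set
$$b_i=(1+\rho-\rho_i)_+,\qquad\psi_i=\frac{b_i}{\sum_kb_k},\qquad
B_{ij}=\psi_j\nabla\psi_i-\psi_i\nabla\psi_j
=\frac{b_j\nabla b_i-b_i\nabla b_j}{(\sum_kb_k)^2}.$$
Then $\psi_i=1$ on $B(q_i,1)$ and $\psi_i=0$ on $B(q_j,1)$ for $j\ne i$. Since
$\sum_kb_k\ge1$,
$$|B_{ij}|\le4,\qquad B_{ij}=-B_{ji},\qquad\sum_jB_{ij}=\nabla\psi_i.$$
On the support of $B_{ij}$ we have $\rho_i,\rho_j\le\rho+1$, and therefore
$\rho\ge r_{ij}/2-1$. For all $i\ne j$ we define the flux $A_{ij}\in T_{q_i}M$ by
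\begin{equation}\label{A}
\la A_{ij},\nu\ra=-\int_MS(B_{ij},\Pi_x^{q_i}\nu).
\end{equation}

\begin{proof}[Proof of Proposition \ref{force}]
Balls of radius $t$ have volume at most $Ct^N$. We test \eqref{divS} with
$\psi_i\Pi_x^{q_i}\nu$ and use \eqref{transp}. This gives
\begin{equation}\label{FA}
F_i=\sum_{j\ne i}A_{ij}+O(\eps^2),\qquad|A_{ij}|\le Ce^{-(1-2\theta)r_{ij}}.
\end{equation}
By the antisymmetry of $B_{ij}$ and \eqref{transp}, for every node $k$,
\begin{equation}\label{anti}
|\Pi_{q_k}^{q_i}A_{ij}+\Pi_{q_k}^{q_j}A_{ji}|
\le C\eps^2(r_{ik}+r_{jk})^2e^{-(1-2\theta)r_{ij}}.
\end{equation}

We now send each flux along the graph. For each ordered pair $(i,j)$ choose a
shortest path from $i$ to $j$, in such a way that the path of $(j,i)$ is its
reverse. For $k\sim l$ define
$$P_{kl}=\sum\Pi_{q_k}^{q_i}A_{ij},$$
where the sum runs over the pairs $(i,j)$ whose path contains the step from $k$ to
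$l$. At most $Cn^2$ pairs with $n_{ij}=n$ have a path through a given node $k$.
For these pairs $r_{ik}+r_{jk}\le2Ln\le Cr_{ij}$, by \eqref{adm}. Hence the right
hand sides of \eqref{anti}, summed over all such pairs, are $O(\eps^2)$.

The sum $\sum_{l\sim k}P_{kl}$ consists of $\sum_jA_{kj}$ and of the pairs whose
path has $k$ as an interior node. Each of the latter occurs in both orders. So
\eqref{FA} and \eqref{anti} give the first formula in \eqref{cons}. The pairs
occurring in $P_{lk}$ are the reverses of those occurring in $P_{kl}$. So
\eqref{anti} and \eqref{transp} give the second formula.

Finally, by \eqref{adm}, \eqref{theta} and \eqref{FA}, for some $\sigma_0>0$,
$$|P_{kl}-A_{kl}|\le C\sum_{n\ge2}n^2e^{-(1-2\theta)L\max\{1+\kappa,\kappa n\}}
\le Ce^{-(1+\sigma_0)L}.$$
Now \eqref{law} follows from Lemma \ref{two}.
\end{proof}

\subsection{The equilibrium}
We return to the metric $g$. Forces and tensions are multiplied by $\eps^{-1}$, so
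that they keep their lengths. Let $x^0$ be the positions of the vertices of
$\Gamma$, and put
$$\ell_e^0=\ell_e(x^0),\qquad T=\Psi(L),\qquad\delta=e^{-\sigma_0L/2}.$$
The error in \eqref{law} is $o(\delta)T$, and also $\eps=o(\delta)T$.

Define $L_e$ by $\Psi(L_e)=w_eT$, so that $L_e=L-\log w_e+O(1/L)$. We divide the
edge $e$ into $m_e=\lfloor\ell_e^0/(\eps L_e)\rfloor$ parts. If they have equal
lengths adding up to $s$, the tension which they carry, in units of $T$, is to
leading order
$$\omega_e(s)=T^{-1}\Psi\big(s/(\eps m_e)\big).$$
By \eqref{Psi}, $\omega_e(\ell_e^0)=w_e+O(\delta)$, and for $|s-\ell_e^0|\le1/L$,
\begin{equation}\label{omega}
C^{-1}\le\omega_e\le C,\qquad C^{-1}L\le-\omega_e'\le CL,\qquad|\omega_e''|\le CL^2.
\end{equation}
Hence $\Theta_e(\xi)=\omega_e(|\xi|)\xi/|\xi|$ is a diffeomorphism from the shell
$\{||\xi|-\ell_e^0|<1/L\}$ in $\R^N$ onto a set which contains a fixed
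neighbourhood of the sphere of radius $w_e$. Moreover $|D\Theta_e|\le CL$, and
$\Theta_e^{-1}$ is bounded in $C^2$.

Our unknowns are the displacement $z$ of the vertices and the variations $h_{e,j}$
of the tension along the edges. They range in the compact convex set
$$\mathcal D=\big\{(z,h):\ z\in\kk(x^0)^\perp,\ |z|\le L^3\delta,\quad
h_{e,j}\in\R^N,\ |h_{e,j}|\le\delta\ \ (1\le j<m_e)\big\}.$$
We put $h_{e,0}=0$ and $x_v=\exp_{x_v^0}z_v$. We identify $T_{x_v}M$ with $\R^N$
by transporting a fixed orthonormal frame from $x_v^0$, and we orient each edge.

\begin{lem}\label{chain}
Let $(z,h)\in\mathcal D$, let $e$ go from $v$ to $v'$, and let
$\bar\xi=\exp_{x_v}^{-1}x_{v'}$. There is $\xi=\bar\xi+O(\delta)$, continuous in
$(z,h)$, with the following property. Let $\gamma_e:[0,1]\to M$ start at $x_v$,
with velocity on $[j/m_e,(j+1)/m_e]$ equal to
$$\xi_j=\Theta_e^{-1}\big(\Theta_e(\xi)+h_{e,j}\big)$$
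in the parallel frame along $\gamma_e$. Then $\gamma_e(1)=x_{v'}$.

The points $\gamma_e(j/m_e)$ form an admissible configuration, with $\kappa$
depending only on $\Gamma$. They are at Hausdorff distance $O(L^3\delta)$ from
$\Gamma$, and consecutive points on $\gamma_e$ are at distance
$\eps(L_e+O(L^4\delta))$.
\end{lem}

\begin{proof}
Let $|\xi-\bar\xi|\le L\delta$. The bounds on $\Theta_e$ give
$\xi_j=\xi+O(\delta)$ and $\partial\xi_j/\partial\xi=\mathrm{Id}+O(L\delta)$. The
curve and its parallel frame solve an ordinary differential equation in the frame
bundle. They depend smoothly on the velocity in $L^\infty([0,1],\R^N)$, with
uniform bounds on bounded sets. Therefore, in a chart,
$$\gamma_e(1)=\exp_{x_v}\xi+O(\delta),\qquad
\partial_\xi\gamma_e(1)=D\exp_{x_v}(\bar\xi)+O(L\delta).$$
Since $\ell_e^0<r_0$, the inverse function theorem gives a unique $\xi$ in this
ball with $\gamma_e(1)=x_{v'}$. It is continuous in $(z,h)$ and
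$\xi-\bar\xi=O(\delta)$. The last sentence of the lemma follows.

As $L\to\infty$, the curves $\gamma_e$ converge to the edges of $\Gamma$ in the
Lipschitz norm. The embedding of $\Gamma$ is bi-Lipschitz, and this property is
stable. So $r_{ij}\ge\kappa_1Ln_{ij}$ for some $\kappa_1>0$ depending only on
$\Gamma$. In particular $r_{ij}\ge2L$ if $n_{ij}\ge2/\kappa_1$.

If $2\le n_{ij}<2/\kappa_1$, there are two cases. If the nodes lie on one chain,
then $r_{ij}\ge(2-o(1))L$. Otherwise they lie on two chains, at $k,l\ge1$ steps
from a common vertex. If $\vartheta$ is the smallest angle of $\Gamma$, then
$$r_{ij}^2\ge(k^2+l^2-2kl\cos\vartheta-o(1))L^2\ge(2-2\cos\vartheta-o(1))L^2.$$
Since $\vartheta>\pi/3$, we have $2-2\cos\vartheta>1$. Thus \eqref{adm} holds for
a small $\kappa$, whose choice does not depend on $\sigma_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{equil}]
Let $(z,h)\in\mathcal D$ and take the configuration of Lemma \ref{chain}.

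\emph{Step 1: the forces along an edge.}
Number the nodes of $e$ from $0$ to $m_e$, and use the parallel frame along
$\gamma_e$. By \eqref{law},
\begin{equation}\label{Pj}
P_{j,j+1}=T\big(\Theta_e(\xi)+h_{e,j}+o(\delta)\big).
\end{equation}
By \eqref{cons}, $F_j=P_{j,j+1}-P_{j-1,j}+O(\eps^2)$ for $0<j<m_e$. We sum these
identities and use $m_e\eps^2\le\eps=o(\delta)T$. The result is
$F_1+\dots+F_j=T(h_{e,j}+o(\delta))$. Therefore
$$h'_{e,j}:=h_{e,j}-T^{-1}(F_1+\dots+F_j)$$
satisfies $|h'_{e,j}|\le\delta$.

\emph{Step 2: the forces at the vertices.}
We have $\Theta_e(\xi)=\Theta_e(\bar\xi)+O(L\delta)$. Moreover, the parallel
transport along $\gamma_e$ differs by $O(\delta)$ from that along the geodesic
with the same ends. By \eqref{Pj} and \eqref{cons}, the tension which $e$ exerts
on either endpoint $v$ is thus
$T\big(\omega_e(\ell_e(x))\tau_{v,e}(x)+O(L\delta)\big)$.

Let $F=(F_v)_v$ be the forces at the vertices of $\Gamma$. We expand at $x^0$,
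using $\mathcal B(x^0,w)=0$, \eqref{omega} and $L^2|z|^2=o(\delta)$:
$$T^{-1}F=-\sum_e\omega_e(\ell_e(x))\nabla\ell_e(x)+O(L\delta)
=-\Lambda z+O(L\delta).$$
Here $\Lambda=H-R^*DR$ and $D=\operatorname{diag}(-\omega_e'(\ell_e^0))$. By
\eqref{reg}, the symmetric operator $\Lambda$ preserves $\kk(x^0)^\perp$. By Lemma
\ref{alg}, it is invertible on this space and $\|\Lambda^{-1}\|\le CL$. Let $\pi$
be the orthogonal projection onto $\kk(x^0)^\perp$. Then
$$z':=z+T^{-1}\Lambda^{-1}\pi F$$
satisfies $|z'|\le CL^2\delta\le L^3\delta$.

\emph{Step 3: the fixed point.}
The map $(z,h)\mapsto(z',h')$ is continuous from $\mathcal D$ to itself. By
Brouwer's theorem it has a fixed point. There $F_i=0$ at every node which is not a
vertex of $\Gamma$, and $\pi F=0$. So $F_v=X(x_v^0)$ in our frames, for a Killing
field $X$ which we can choose with $\|X\|_{C^1}\le C|F|$.

Since $X$ is a Killing field and $S$ is symmetric, $\int_M(\dv S)(X)=0$. By
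\eqref{divS} and \eqref{Fc}, only the supports of the $Z_v$ contribute to this
integral. On them $X=\Pi F_v+o(1)|F|$. The definition of $F_v$ and \eqref{Fc} then
give $(1+o(1))|F|^2=0$. Hence all the forces vanish. The remaining claims follow
from Lemma \ref{chain}, with $\sigma=\sigma_0/4$.
\end{proof}

\section{The construction of nets}\label{nets}

In this section we prove Theorems \ref{exist} and \ref{dim}. We begin with a rigid
framework, put its edges under tension by means of recurrent geodesics, and then
split the vertices in order to open the angles.

A \emph{framework} is a graph realized in $M$ as in Definition \ref{net}, but
without weights. It is \emph{rigid} if $\ker R=\kk(x)$ and no nonzero Killing
field vanishes at all its vertices. In that case $R^*$ maps onto $\kk(x)^\perp$.
In other words, any system of loads orthogonal to $\kk(x)$ can be cancelled by
changing the weights. Rigidity persists under small displacements of the vertices,
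because $R$ has the largest possible rank. We call $w_e\tau_{v,e}$ the \emph{pull}
of $e$ at $v$.

\subsection{Three operations on nets}

\begin{lem}\label{ops}
Let $\Gamma$ be a regular net such that no nonzero Killing field vanishes at all
its vertices. For small $t>0$, each of the following operations gives a net with
the same two properties, after the old positions and weights are changed by $O(t)$.
\begin{enumerate}
\item[(i)] Subdividing an edge.
\item[(ii)] Adding edges of weight $t$ between nonadjacent vertices at distance in
$(0,r_0)$.
\item[(iii)] Merging two pulls $f_1,f_2$ at a vertex $v$, where $f_1+f_2\ne0$. This
means that their two edges now start from a new vertex $\exp_{x_v}(tf)$, which is
joined to $x_v$ by an edge of weight $|f|$, with $f=f_1+f_2+O(t)$.
\end{enumerate}
In {\rm(iii)}, if $\Gamma$ is embedded and $f_1,f_2$ span a plane which contains no
other pull at $v$, then the new net is embedded.
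\end{lem}

\begin{proof}
At a subdivision point, the vertex condition on a flex says that it is $C^1$. So
subdividing does not change the flexes, and (i) holds.

Trivialize the tangent spaces near the positions $x^0$ of $\Gamma$, and let $\pi$
be the projection onto $\kk(x^0)^\perp$. By regularity, $\pi\mathcal B$ is a
submersion at $\Gamma$. In case (ii), the implicit function theorem therefore
solves the projected balance equations for small $t$. The remaining imbalance lies
in $\kk(x^0)$. By \eqref{perp} it is orthogonal to the nearby space $\kk(x)$, so
it vanishes. The rank of the differential does not drop, so the new net is regular.

In case (iii) we take $(x,w,f)$ as unknowns. We impose balance at the new vertex.
We also impose the projected equations at the old vertices, where the imbalance of
the new vertex is added to that of $v$. This system is smooth up to $t=0$. There
it says that $f$ is the sum of the two pulls and that $\pi\mathcal B(x,w)=0$. So
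it is a submersion, and we conclude as before.

For the last claim, use normal coordinates at $x_v$. The three edges at the new
vertex lie within an angle $O(t)$ of the plane of $f_1,f_2$, and they leave that
vertex in distinct directions. The other edges at $v$ are rays which make a fixed
positive angle with this plane. So no crossing appears.
\end{proof}

\subsection{Existence of wide regular nets}
Fix $0<r<r_0/4$.

\begin{lem}\label{frame}
There is a finite $r/4$-dense set $Y\subset M$ with the following properties,
which persist under small perturbations of $Y$.
\begin{enumerate}
\item[(a)] For every $y\in M$ and every unit $\nu\in T_yM$ there are $N$ points of
$Y$, at distance in $(0,r)$ from $y$, whose unit directions $\tau$ from $y$ are
linearly independent and satisfy $|\la\tau,\nu\ra|<1/4$.
\item[(b)] Joining the points of $Y$ at distance less than $r$ gives a rigid framework.
\end{enumerate}
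\end{lem}

\begin{proof}
The unit tangent bundle is compact, so there is a finite $r/4$-dense set $Y_0$
which satisfies (a), together with all its small perturbations. For a finite set
$Y\supset Y_0$, let $\mathcal F(Y)$ be the kernel of $R$ for the framework in (b).
By (a), an element of $\mathcal F(Y)$ is determined by its values on $Y_0$. So the
restriction $\mathcal F(Y')\to\mathcal F(Y)$ is injective for $Y'\supset Y$.
Choose $Y$ with $\dim\mathcal F(Y)$ minimal. Then all these restrictions are
bijective.

Consequently each element of $\mathcal F(Y)$ extends to a vector field $J$ on $M$
which preserves to first order all distances less than $r$. By (a), near any point
$J$ solves an invertible linear system with smooth coefficients, so $J$ is smooth.
Also $\la J,\dot\gamma\ra$ is constant along every geodesic $\gamma$. Hence $J$ is
a Killing field. By (a) again, a Killing field which vanishes on $Y$ is zero.
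\end{proof}

Theorem \ref{exist} follows from the next proposition, applied to a sufficiently
dense family of segments.

\begin{prop}\label{build}
Let $N\ge3$ and let $I_1,\dots,I_k$ be disjoint geodesic segments of length less
than $r$. There is a wide regular net, with all vertices of degree three, which
has edges $I_1',\dots,I_k'$ arbitrarily close to $I_1,\dots,I_k$. No nonzero
Killing field vanishes at all its vertices.

Suppose in addition that $\mathcal T$ is a finite union of geodesic segments,
which depends continuously on the endpoints of the $I_j$ and contains none of
them. Then we can arrange that $\mathcal T$, computed from the $I_j'$, meets no
edge other than the $I_j'$.
\end{prop}

\begin{proof}
\emph{Step 1: a rigid framework.}
Let $Y^0$ be the set of endpoints of the $I_j$. Take perturbed copies $Y^1,Y^2$ of
$Y$ such that the three sets are disjoint, and call their points \emph{hubs}. Join
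two hubs if they are at distance less than $r$ and are not both in $Y^0$. Add the
segments $I_j$, and call all these edges \emph{bars}.

After a small perturbation, no two bars at a hub are parallel. By Lemma
\ref{frame}, each hub has $N$ independent bars going to $Y^1$ and $N$ going to
$Y^2$, so the framework is rigid. Moreover, for each unit vector $\nu$ at a hub,
some bar at that hub has a direction $\tau$ with $|\la\tau,\nu\ra|<1/3$. Let
$\eta>0$ be small in terms of this framework.

\emph{Step 2: closing the bars.}
Call a pair $(a,b)$ of points at distance in $(0,r_0)$ \emph{closable} if there is
a geodesic $\gamma$ from $b$ to $a$, longer than $2r_0$, with two properties. Its
endpoints are not conjugate along it. The closed curve formed by $\gamma$ and the
segment from $a$ to $b$ turns by less than $\eta$ at $a$ and at $b$.

Closable pairs form an open set, by the inverse function theorem. They are also
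dense. Indeed, let the segment from $a$ to $b$ have length $\ell$ and final unit
velocity $\nu$. By Poincar\'e's recurrence theorem, there is a geodesic $\gamma$
with $\dot\gamma(0)$ arbitrarily close to $\nu$ and
$\dot\gamma(t_n)\to\dot\gamma(0)$ for some $t_n\to\infty$. Then
$\dot\gamma(t_n-\ell)$ is close to the initial velocity of the segment. Conjugate
times are isolated, so we can stop $\gamma$ at a nonconjugate time near $t_n-\ell$.

A finite intersection of open dense sets is dense. So, after moving the hubs
arbitrarily little, every bar is closable. We add the closing geodesics to the
graph, and subdivide them by new vertices, called \emph{beads}, into edges shorter
than $r$. Crossings are ignored for now.

Give weight $1$ to all edges. The imbalance is zero at the beads and $O(\eta)$ at
the hubs. By \eqref{perp} and rigidity, it is cancelled by changing the weights of
the bars by $O(\eta)$. The resulting net is regular. Indeed, after subtracting a
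Killing field, a flex vanishes at the hubs, and hence on the bars. On a closing
geodesic it is then a Jacobi field which vanishes at two nonconjugate points.

\emph{Step 3: general position.}
Apply Lemma \ref{frame}(a) at each bead, with $\nu$ tangent to its geodesic. Join
the bead to the resulting $N$ hubs of $Y^1$ and $N$ hubs of $Y^2$. By the
condition on the directions, these hubs were not adjacent to it. Call the new
edges \emph{wires}. By Lemma \ref{ops}(ii) we can give them positive weights, with
sum less than $\eta$, while changing the net arbitrarily little.

The framework is now rigid, and it stays rigid if any one vertex is deleted. This
is because one of $Y^1,Y^2$ is left intact, and all the other vertices are
attached to it by $N$ independent edges. In particular, every small displacement
of the vertices is compensated by a small change of the weights, and all nearby
nets are regular. We claim that the following conditions are open and dense among
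these nets.
\begin{enumerate}
\item[(G1)] Edges without a common vertex are disjoint, and $\mathcal T$ meets no
edge other than the $I_j$.
\item[(G2)] If the pulls at a vertex are divided into four nonempty groups, then
the sums of any three of the groups are linearly independent.
\end{enumerate}
Openness is clear. The short geodesics from a given point to a segment which does
not contain it, and their short extensions, fill a set of dimension at most two.
Since $N\ge3$, and since each edge other than the $I_j$ has an endpoint outside
$Y^0$, condition (G1) is dense.

For (G2), fix a vertex $v$. Any nearby pulls at $v$ with sum zero can be realized
by moving the neighbours of $v$ and changing the weights of the edges at $v$. The
resulting imbalance at the other vertices is cancelled by the rigid framework
obtained by deleting $v$. Since $N\ge3$, generic pulls with sum zero satisfy (G2).

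We choose a net which satisfies both conditions. Its vertices have degree at least
four, so by (G2) the edges at a vertex have distinct directions. Hence it is embedded.

\emph{Step 4: opening the angles.}
We merge pulls by Lemma \ref{ops}(iii), one pair at a time, until all vertices
have degree three. Each operation changes the net as little as we wish. So the
pulls at a hub or a bead stay close to sums of groups of the original pulls, and
(G2) shows that the net stays embedded. The condition on $\mathcal T$ is preserved
too. Merging $f_1$ and $f_2$ creates a vertex whose pulls are close to $f_1$,
$f_2$ and $-f_1-f_2$. It remains to choose the order.

At a bead, we merge the wires successively with one of the two large pulls, until
three pulls remain. At a hub, we first merge each wire with the pull of a bar
which makes with it an angle whose cosine lies in $(-1/3,1/3)$. At all the
vertices of degree three obtained in this way, the cosines of the angles are at
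most $1/3+O(\eta)<1/2$.

The pulls left at a hub are $O(\eta)$-close to $\pm\tau_1,\dots,\pm\tau_n$, where
the $\tau_i$ are the pairwise nonparallel directions of the bars in Step 1. For
$i=2,\dots,n$ choose $f\in\{\tau_i,-\tau_i\}$ with $\la\tau_1,f\ra\le0$. Merge
$\tau_1$ with $f$, and then merge $\tau_1+f$ with $-f$. This restores the pull
$\tau_1$. For $i=n$ we omit the second operation, since only three pulls remain.
Up to a common sign and an error $O(\eta)$, each of these vertices has the pulls
$\tau_1$, $f$, $-\tau_1-f$, whose mutual angles are at least $\pi/2$. So the final
net is wide.
\end{proof}

\subsection{Concentration sets of every dimension}

\begin{proof}[Proof of Theorem \ref{dim}]
By a diagonal argument, a Hausdorff limit of concentration sets is a concentration
set. In view of Theorem \ref{main}, it suffices to exhibit limits of wide regular
nets. By Theorem \ref{exist}, $M$ is such a limit.

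Take the corners $y_a$, $a\in\{0,1\}^N$, of a small cube centred at the origin of
normal coordinates. We define $\Phi:[0,1]^N\to M$ by $\Phi(a)=y_a$ and by
successive geodesic interpolation. That is, for $j=1,\dots,N$, the curve
\begin{equation}\label{level}
[0,1]\ni t_j\mapsto\Phi(t_1,\dots,t_j,a_{j+1},\dots,a_N),\qquad a_i\in\{0,1\},
\end{equation}
is the minimizing geodesic between its endpoints. We call it a segment of
\emph{level} $j$. After rescaling, $\Phi$ tends to the identity in $C^1$ as the
cube shrinks. So we may assume that $\Phi$ is an embedding whose coordinate curves
meet at angles in $(\pi/3,2\pi/3)$. This remains true if the corners are moved
slightly.

For $t\in(0,1)^{N-1}$, let $\mathcal T(t)$ be the union of the segments
\eqref{level} of levels $j=2,\dots,N$ whose first $j-1$ coordinates are those of
$t$. We apply Proposition \ref{build} to the $2^{N-1}$ segments of level one and
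to $\mathcal T(\frac12,\dots,\frac12)$. We get a wide regular net $\Gamma$, and we
redefine $\Phi$ by using the endpoints of the edges $I_j'$ as corners. By
continuity, there is a closed cube $E_0\subset(0,1)^{N-1}$ such that, for
$t\in E_0$, the set $\mathcal T(t)$ meets $\Gamma$ only in the segments of level one.

Choose a nonempty compact set $E\subset E_0$ of Hausdorff dimension $s-1$, and put
$$K=\Gamma\cup\bigcup_{t\in E}\mathcal T(t)
=\Gamma\cup\bigcup_{j=2}^N\Phi\big(E^{j-1}\times[0,1]\times\{0,1\}^{N-j}\big),$$
where $E^{j-1}$ is the projection of $E$ onto the first $j-1$ coordinates. This
set is compact and connected. Projections do not increase the Hausdorff dimension,
and a product with an interval increases it by one. So $K$ has dimension $s$.

Let $E'\subset E$ be finite and nonempty, and let
$K'=\Gamma\cup\bigcup_{t\in E'}\mathcal T(t)$. Two distinct segments \eqref{level}
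in $K'$ meet only if their levels are consecutive, say $j-1$ and $j$. They then
meet at an endpoint of the latter which is interior to the former, and no third
segment passes through that point. Thus $K'$ is an embedded geodesic graph with
all angles larger than $\pi/3$.

Starting from $\Gamma$, we add its segments level by level, by Lemma \ref{ops}(i)
and (ii) with sufficiently small weights. This gives wide regular nets arbitrarily
close to $K'$. As $E'$ becomes dense in $E$, the sets $K'$ converge to $K$.
\end{proof}

\appendix

\section{Two auxiliary estimates}\label{app}

\begin{lem}\label{two}
There is $\sigma_0>0$ such that, for $i\sim j$, the flux \eqref{A} satisfies
$$A_{ij}=\Psi(r_{ij})e_{ij}+O\big(e^{-(1+\sigma_0)L}\big).$$
\end{lem}

\begin{proof}
We use normal coordinates $y$ at $q_i$ on the ball $|y|\le3L$, in which $q_j$ is
the point $y_j=r_{ij}e_{ij}$. On this ball the metric, the transport $\Pi$, the
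distance functions and their gradients differ from the Euclidean ones by
$O(\eps^2L^3)$, which is negligible.

Let $\Omega=\{\rho_i\le0.51L,\ \rho_j\le0.51L\}$. By the parallelogram law and
\eqref{adm}, $\Omega$ lies within $0.11L$ of the midpoint of $q_i$ and $q_j$,
while every other $q_k$ is at distance at least $0.86L$ from this midpoint. So
$\rho_k\ge0.75L$ on $\Omega$, and there $\psi_i+\psi_j=1$. It follows that
$B_{ij}=\nabla\psi$ on $\Omega$, where $\psi$ is a fixed Lipschitz function of
$\rho_i-\rho_j$. It equals $1$ where $\rho_i-\rho_j\le-1$ and $0$ where
$\rho_i-\rho_j\ge1$.

Put $V=\beta G(y)+\beta G(y-y_j)$ and
$$S_0=\tfrac12\big(|\nabla V|^2+V^2\big)\mathrm{Id}-dV\otimes dV.$$
On $\Omega\cap\operatorname{supp}\nabla\psi$ we have $\rho_i,\rho_j\ge L/2-C$. By
\eqref{UG}, \eqref{sum} and \eqref{bounds}, on this set
$$|V|+|\nabla V|\le Ce^{-L/2},\qquad|u-V|+|\nabla(u-V)|\le Ce^{-(1+\alpha)L/2}.$$
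Hence $S=S_0+O(e^{-(1+\alpha/2)L})$ there.

Outside $\Omega$ we have $\rho\ge0.51L-1$ on the support of $B_{ij}$, and
$\rho_i,\rho_j\ge0.51L-1$ on the support of $\nabla\psi$. These regions contribute
$O(e^{-1.02(1-2\theta)L})$ to the integrals of $S$ and $S_0$ respectively. By
\eqref{theta}, for some $\sigma_0\in(0,1)$ and every unit vector $\nu$,
$$\la A_{ij},\nu\ra=-\int_{1<|y|<3L}S_0(\nabla\psi,\nu)\,dy
+O\big(e^{-(1+\sigma_0)L}\big).$$
Now $\dv S_0=0$ away from $0$ and $y_j$, and $\psi$ vanishes near $y_j$. By the
divergence theorem, the first term equals $\int_{|y|=1}S_0(n,\nu)+O(e^{-2L})$,
where $n=y/|y|$.

Write $V=\beta G+V_1$ and expand the quadratic expression $S_0$. The part which is
quadratic in $G$ has zero flux by radial symmetry. The part which is quadratic in
$V_1$ has zero flux because it is smooth and divergence free in the unit ball. The
mixed part is divergence free in the punctured ball, and its flux density is
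$\beta\la GV_1n-G'\nabla V_1,\nu\ra$. Shrinking the sphere to the origin, we find
that its flux is
$$\beta\la\nabla V_1(0),\nu\ra=-\beta^2G'(r_{ij})\la e_{ij},\nu\ra.\qedhere$$
\end{proof}

The operator in the next lemma has the form of the stiffness matrix of a
prestressed framework (compare \cite{CW}). No definiteness of $H$ is needed.

\begin{lem}\label{alg}
Let $H$ be a symmetric operator on a Euclidean space, and let $R$ be a linear map
from it to another Euclidean space, with $\ker H\cap\ker R=0$. Let $c>0$. If $L$
is large and $D$ is symmetric with $cL\le D\le L/c$, then $H-R^*DR$ is invertible
and its inverse has norm at most $CL$.
\end{lem}

\begin{proof}
Otherwise there are $L_n\to\infty$, operators $D_n$ and unit vectors $z_n\to z$ with
\begin{equation}\label{seq}
Hz_n-R^*y_n=o(1/L_n),\qquad y_n:=D_nRz_n.
\end{equation}
Pairing \eqref{seq} with the component of $z_n$ orthogonal to $\ker R$ gives
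$cL_n|Rz_n|^2\le C|Rz_n|$. So $|Rz_n|\le C/L_n$ and $Rz=0$. Moreover
$R^*y_n\to Hz$, so we can write $Hz=R^*(y_n+y_n')$ with $y_n'\to0$. Pairing
\eqref{seq} with $z$ now gives
$$o(1/L_n)=\la z_n,Hz\ra=\la Rz_n,y_n+y_n'\ra=\la D_n^{-1}y_n,y_n\ra+o(1/L_n).$$
Since $D_n^{-1}\ge c/L_n$, we get $y_n\to0$. Hence $Hz=0$, which contradicts
$\ker H\cap\ker R=0$.
\end{proof}

\end{document}
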